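\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\let\eps=\varepsilon
\def\dvec{\boldsymbol{d}}
\def\XX{\boldsymbol{X}}
\def\AA{\boldsymbol{A}}
\def\PP{\boldsymbol{P}}
\def\cP{\mathcal{P}}
\def\cF{\mathcal{F}}
\def\cR{\mathcal{R}}
\def\cJ{\mathcal{J}}
\def\cT{\mathcal{T}}
\def\cE{\mathcal{E}}
\def\Ex{\mathbb{E}}
\def\ii{\mathrm{i}}
\def\dmin{d_{\min}}
\def\dmax{d_{\max}}
\def\xmax{x_{\max}}
\def\OO{\widetilde{O}}
\def\wt{\operatorname{wt}}
\def\abs#1{\lvert#1\rvert}
\def\norm#1{\lVert#1\rVert}
\def\av#1{\langle#1\rangle}

\title{Graphs with specified degrees and forbidden edges\\ at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the graphs that have degree sequence $\dvec$ and avoid a given graph
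$\XX$, to arbitrary polynomial precision. The only hypotheses are that the
edge probabilities at the saddle point are spread out and have a spectral gap.
The degrees may be bounded, linear in $n$ or anything between, and may be very
irregular. The graph of permitted edges needs only polylogarithmic degree, and
we show that the formula fails below logarithmic degree. Earlier results of this
precision, beyond the sparse range, required the permitted graph to have linear
degree and the counted graphs to have polynomial degree.

The proof combines switchings along a random alternating walk with loop
equations. It extends work of McKay (2011) and of Isaev and McKay (2025).
\end{abstract}

\section{Introduction}\label{s:intro}

Fix a vector $\dvec=(d_1,\ldots,d_n)$ of positive integers with even sum $2E$,
and a simple graph $\XX$ on $\{1,\ldots,n\}$. We write $G(\dvec,\XX)$ for the
number of simple graphs with degree sequence $\dvec$ that use no edge of $\XX$.
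These are the $\dvec$-factors of the complement $\Gamma$ of $\XX$.
The probability that a random graph with given degrees avoids or contains a
given graph is a ratio of two such numbers. Let $\dmin,\dmax$ be the extreme
entries of $\dvec$, and let $\xmax$ be the maximum degree of~$\XX$.

In the sparse range, McKay~\cite{M85} found $G(\dvec,\XX)$ asymptotically when
$\dmax^2(\dmax+\xmax)^2=o(E)$. Our starting point is his theorem for the dense
range~\cite[Theorem~3]{M11}, which builds on~\cite{MW90}. It has relative error
$O(n^{-b})$ with $b<\frac12$. It requires the average degree $d$ to satisfy
$\min\{d,n-d-1\}=\Omega(n/\log n)$, and, for a small $a>0$, that $\xmax$ and all
$d_j-d$ be $O(n^{1/2+a})$ and that $\XX$ have $O(n^{1+2a})$ edges.

A much wider variation of linear degrees was allowed by Barvinok and
Hartigan~\cite{BH} for empty $\XX$, and by Isaev and McKay~\cite{IM18} for
sparse $\XX$. Liebenau and Wormald~\cite{LW} closed the gap between the sparse
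and dense ranges for near-regular $\dvec$ and empty~$\XX$. Perfect matchings of
dense graphs were treated by McCullagh~\cite{McC} in the bipartite case and
recently by Yi~\cite{Yi}.

The strongest general result that we know is due to Isaev and
McKay~\cite{IM25}. They obtain relative error $O(n^{-p})$ for any fixed~$p$.
Besides conditions on expansion and distance from bipartiteness, they assume that
\begin{enumerate}\itemsep=0pt
\item[(i)] $\Gamma$ has minimum degree $\Omega(n)$;
\item[(ii)] the factor and its complement in $\Gamma$ have average degree at
 least a fixed power of~$n$;
\item[(iii)] the numbers $\beta_j$ in \eqref{beta} below differ by $O(1)$.
\end{enumerate}
We will remove (ii) and (iii), and replace the linear bound in (i) by a power of
$\log n$.

\medskip
Suppose that numbers $\lambda_{jk}\in(0,1)$ are given for the edges
$jk\in\Gamma$, with
\begin{equation}\label{mean}
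  \sum_k\lambda_{jk}=d_j\qquad(1\le j\le n),
\end{equation}
where $\lambda_{jk}=0$ for $jk\notin\Gamma$. Choose each edge $jk$ independently
with probability $\lambda_{jk}$, and let $\cP$ be the probability that the
degree sequence is~$\dvec$. The case needed for counting is the saddle point
\begin{equation}\label{beta}
  \lambda_{jk}=\frac{e^{\beta_j+\beta_k}}{1+e^{\beta_j+\beta_k}}
  \qquad(jk\in\Gamma).
\end{equation}
Then all $\dvec$-factors are equally likely, and
\begin{equation}\label{count}
  G(\dvec,\XX)=\cP\prod_{jk\in\Gamma}
     \lambda_{jk}^{-\lambda_{jk}}(1-\lambda_{jk})^{-(1-\lambda_{jk})}.
\end{equation}
Our estimate of $\cP$ does not need~\eqref{beta}. It uses the parameters
\[
  w_{jk}=\lambda_{jk}(1-\lambda_{jk}),\qquad
  \eps=\max_{j,k}\frac{\lambda_{jk}}{d_j},\qquad
  \eta=\Bigl(\frac{\eps}{\dmin}\Bigr)^{1/2},
\]
and the largest $\gamma\le1$ such that, for all $\theta\in\mathbb R^n$,
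\begin{equation}\label{gap}
\begin{split}
  \sum_{jk\in\Gamma}w_{jk}(\theta_j+\theta_k)^2&\ge\gamma\sum_jd_j\theta_j^2,\\
  \sum_{jk\in\Gamma}w_{jk}(\theta_j-\theta_k)^2&\ge
      \gamma\min_{a\in\mathbb R}\sum_jd_j(\theta_j-a)^2 .
\end{split}
\end{equation}
We always assume $\gamma>0$. Let $Q$ be the matrix of the quadratic form on the
left of the first line. It is the covariance matrix of the degrees.

A first guess for $\cP$ is the Gaussian density at the mean,
$(2\pi)^{-n/2}(\det Q)^{-1/2}$, doubled because the degree sum is always even.
The saddle-point method corrects this guess by a formal series. Let $Y$ be a
centred Gaussian vector with covariance $Q^{-1}$, put
\[
 \psi_p(\theta)=\log\bigl(1+p(e^{\ii\theta}-1)\bigr)-\ii p\theta
    +\tfrac12p(1-p)\theta^2,
\]
and define $c_1,c_2,\ldots$ by the identity of formal power series
\begin{equation}\label{cdef}
  \sum_{\ell\ge1}c_\ell z^\ell=\log\Ex\exp\Bigl(z^{-1}\sum_{jk\in\Gamma}
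     \psi_{\lambda_{jk}}\bigl(z^{1/2}(Y_j+Y_k)\bigr)\Bigr).
\end{equation}
Each $c_\ell$ is a finite sum of Gaussian cumulants. These are the cumulants
used in~\cite{IM25}, grouped by order.

For small degrees the series is useless as it stands, because it contains a copy
of Stirling's series for each $d_j!$. Our main theorem says that this is its only
defect. Write $k!=\sqrt{2\pi k}\,(k/e)^ke^{s(k)}$ and
$s(k)\sim\sum_{\ell\ge1}s_\ell k^{-\ell}$, where
$s_\ell=B_{\ell+1}/(\ell(\ell+1))$ and $B_\ell$ are the Bernoulli numbers.
Restore the factorials by defining
\[
  \widehat\cP=\frac{2}{(\det Q)^{1/2}}\prod_{j=1}^n
      \frac{d_j^{\,d_j+1/2}e^{-d_j}}{d_j!},\qquad
  \Phi_\ell=c_\ell+s_\ell\sum_{j=1}^nd_j^{-\ell}.
\]

\begin{thm}\label{main}
There is an absolute constant $c$ with the following property. Let $r\ge1$ be an
integer, put $L=2r\gamma^{-1}\log n$, and suppose that $\eps\le L^{-4c}$. Then
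\[
  \cP=\widehat\cP\,\exp\Bigl(\,\sum_{\ell=1}^{r-1}\Phi_\ell+\rho\Bigr),
  \qquad\text{where}\quad
  \abs\rho\le E\,(L^c\eta)^{r+1}\le E\,\eps^{(r+1)/4}.
\]
\end{thm}

Here $r$ may depend on $n$. The terms obey a matching bound, which we will also
need for degrees that are not integers.

\begin{thm}\label{terms}
Let the $d_j$ in \eqref{mean} be real numbers with sum $2E$ and $\dmin\ge\eps$.
Then $\abs{\Phi_r}\le E\,(L^c\eta)^{r+1}$ for all $r\ge1$, with $c$ and $L$ as in
Theorem~\ref{main}.
\end{thm}

The hypotheses of Theorem~\ref{main} include those of~\cite[Theorem~3]{M11},
after complementing in $\Gamma$ if necessary; see Section~\ref{s:cases}.
Theorem~\ref{sharp} shows that a condition of the form
$\eps\le(\log n)^{-O(1)}$ cannot be dropped, but we have not found the best
exponent. In one respect \cite{IM25} is not superseded: its isoperimetric
condition permits smaller cuts in a dense $\Gamma$ than our condition
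on~$\gamma$. Neither result covers bipartite~$\Gamma$.

\begin{proof}[Outline of the proof]
We never estimate the Cauchy integral. In Section~\ref{s:interp} we interpolate
between our random graph and a pairing model, for which the answer is exact.
The logarithmic derivative along the way is the value of a linear functional that
satisfies the same ``loop equations'' as its formal saddle-point expansion.
Section~\ref{s:loop} shows that these equations determine the functional, provided
its high moments are small. That is proved in
Sections~\ref{s:walk}--\ref{s:moments} by a switching which follows a random
alternating walk. The key point is that the walk is doubly stochastic and mixes
rapidly in \emph{every} configuration, whatever the density.
Section~\ref{s:finish} assembles both theorems.
\end{proof}

Several ingredients have precedents. Long alternating paths were used for
switchings in pseudorandom graphs in~\cite{GIM,BIM}, and for perfect matchings of
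expanders in~\cite{ENO}. Our slots come from the pairing model~\cite{Bol}.
Combining loop equations with an a priori bound and an interpolation is a standard
plan in random matrix theory~\cite{Joh,BG}, and recursions for ratios of counts
are the basis of~\cite{LW}.

Implied constants are absolute unless stated otherwise. The letter $C$ denotes an
absolute constant that may change between occurrences.

\section{Special cases and subgraph probabilities}\label{s:cases}

We begin with hypotheses that are easy to check. Let $g_1,\ldots,g_n$ be the
degrees of $\Gamma$, let $g_{\min}$ be the least, and put $\lambda=2E/\sum_jg_j$.
Replacing $d_j$ by $g_j-d_j$ does not change $G(\dvec,\XX)$, so the condition
$\lambda\le\frac12$ below is only a normalization. Let $\PP$ be the transition
matrix of simple random walk on~$\Gamma$. Let $\gamma_0$ be the largest number
such that all but one of its eigenvalues lie in $[\gamma_0-1,1-\gamma_0]$.

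\begin{cor}\label{range}
There are absolute constants $a_0,a_1>0$ such that, in each of the following
cases, \eqref{mean} and \eqref{beta} have a solution for large $n$, and
Theorem~\ref{main} with $r=\lceil\log n\rceil$ gives $G(\dvec,\XX)$ with
relative error $n^{-\omega(1)}$.
\begin{enumerate}\itemsep=0pt
\item[(a)] $\dmax(\dmax+\xmax)\le a_0E$.
\item[(b)] $g_{\min}\ge(\gamma_0^{-1}\log n)^{a_1}$, $\lambda\le\frac12$, and
 $\abs{d_j/(\lambda g_j)-1}\le a_0(\gamma_0/\log n)^2$ for all $j$.
\item[(c)] $g_{\min}\ge(\gamma_0^{-1}\log n)^{a_1}$, $\lambda\le\frac12$, and there
 is a solution with $\max_{j,k}\abs{\beta_j-\beta_k}=O(1)$.
\end{enumerate}
\end{cor}

\begin{proof}
In each case we show that $\eps\le L^{-4c}$. The error is then at most
$n^2\eps^{(\log n)/4}$.

In case (c), $\lambda_{jk}$ and $w_{jk}$ are $\Theta(\lambda)$ on $\Gamma$, and
$d_j=\Theta(\lambda g_j)$. Hence $\eps=O(1/g_{\min})$ and
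$\gamma=\Omega(\gamma_0)$.

In case (b), put $\beta_j=\frac12\log\frac{\lambda}{1-\lambda}+v_j$. For
$\norm v_\infty\le1$, equation \eqref{mean} becomes
\[
  (1-\lambda)\bigl((I+\PP)v\bigr)_j=d_j/(\lambda g_j)-1+O(\norm v_\infty^2).
\]
Lemma~\ref{inverse} gives $\norm{(I+\PP)^{-1}}_\infty=O(\gamma_0^{-1}\log n)$.
Brouwer's theorem therefore gives a solution in the cube
$\norm v_\infty\le a_0^{1/2}\gamma_0/\log n$ if $a_0$ is small, and (c) applies.

In case (a), put $\beta_j=\log(d_j/\sqrt{2E})+v_j$ and $\pi_j=d_j/(2E)$. For
$\norm v_\infty\le1$, equation \eqref{mean} has the form
$v_j+\log\sum_k\pi_ke^{v_k}=h_j(v)$, with $h_j$ continuous and $O(a_0)$.
A fixed point of the map $v_j\mapsto h_j(v)-\frac12\log\sum_k\pi_ke^{h_k(v)}$
solves this, and Brouwer's theorem provides one. Then
$w_{jk}=(1+O(a_0))d_j\pi_k$ on $\Gamma$, and $\eps=O(\dmax/E)=O(n^{-1/2})$.
The weights $d_j\pi_k$ on all pairs, including the diagonal, satisfy \eqref{gap}
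with constant~1. The pairs outside $\Gamma$ contribute only
$O(a_0)\sum_jd_j\theta_j^2$, and in the second line we may assume
$\sum_jd_j\theta_j=0$. So $\gamma\ge\frac14$.
\end{proof}

Case (a) has no regularity assumption. If $\xmax\le(\frac12-a)n-1$, any two rows of
$\PP$ overlap in mass at least $2a$, so $\gamma_0\ge2a$. Thus (b) covers the range
of~\cite[Theorem~3]{M11}, and allows nearly half of the edges at each vertex to be
forbidden.

When $\Gamma$ and $\dvec$ are both regular, the leading terms have a closed form.

\begin{cor}\label{reghost}
Let $\Gamma$ be $\Delta$-regular with adjacency matrix $\AA$, where
$\Delta\ge(\gamma_0^{-1}\log n)^{a_1}$. Let $\dvec=(d,\ldots,d)$ with
$1\le d\le\Delta-1$ and $dn$ even. Then
\[
 G(\dvec,\XX)=\frac{2\bigl(\lambda^\lambda(1-\lambda)^{1-\lambda}\bigr)^{n\Delta/2}
   \binom\Delta d^n}{\det(I+\AA/\Delta)^{1/2}}
   \exp\Bigl(-\frac n{4\Delta}
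     +O\Bigl(\frac{n(\gamma_0^{-1}\log n)^{C}}{\Delta^2}\Bigr)\Bigr).
\]
\end{cor}

This is an asymptotic formula for expanders of degree $n^{1/2}(\log n)^{C}$ or
more. Suppose $\XX$ is $x$-regular with $x\le(\frac12-a)n$ for a fixed $a>0$.
Applying the corollary to $\XX$ and to the empty graph gives the probability that
a random $d$-regular graph avoids $\XX$, for $1\le d\le n-x-2$. Using degree $d-x$
in the numerator gives the probability that it contains $\XX$, for $x<d\le n-2$.
In both cases the relative error is $O(n^{-1}(\log n)^C)$.

\begin{cor}\label{regular}
There are polynomials $q_1,q_2,\ldots$ with $\deg q_j\le(j-1)/2$ such that the
following holds for each fixed $k\ge1$. Uniformly for $1\le d\le n-2$ with $dn$
even, the number of $d$-regular graphs on $n$ vertices is
\[
 \sqrt2\,\bigl(\lambda^\lambda(1-\lambda)^{1-\lambda}\bigr)^{\binom n2}
 \binom{n-1}d^{\!n}\exp\Bigl(\,\sum_{j=1}^k\frac{q_j(1/w)}{n^{j-1}}
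    +O\bigl(w^{-\lfloor k/2\rfloor}n^{-k}\bigr)\Bigr),
\]
where $\lambda=d/(n-1)$, $w=\lambda(1-\lambda)$, and the implied constant depends
on~$k$.
\end{cor}

Isaev and McKay~\cite{IM25} proved such an expansion when $\min\{d,n-d-1\}$ is at
least a power of~$n$, computed seven terms, and gave evidence that the restriction
is unnecessary. De~Panafieu~\cite{Pan} found an expansion for constant~$d$.

\begin{proof}[Proof of Corollaries~\ref{reghost} and~\ref{regular}]
By complementation assume $\lambda=d/\Delta\le\frac12$. Take
$\lambda_{jk}=\lambda$ and $w=\lambda(1-\lambda)$. Then $\eps=1/\Delta$,
$\gamma\ge\gamma_0/2$ and $Q=w(\Delta I+\AA)$. In this proof $r$ is fixed, and
$\OO$ hides a factor $(\gamma_0^{-1}\log n)^{O(1)}$ with constants depending on~$r$.
Define
\[
 \Psi_\ell=\Phi_\ell+ns_\ell\bigl((\Delta-d)^{-\ell}-\Delta^{-\ell}\bigr)
  =c_\ell+ns_\ell\Delta^{-\ell}\bigl(\lambda^{-\ell}+(1-\lambda)^{-\ell}-1\bigr).
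\]
Theorem~\ref{main}, with Stirling's series for $\Delta!$ and $(\Delta-d)!$, shows
that $G(\dvec,\XX)$ is the factor in front of the exponential in
Corollary~\ref{reghost} multiplied by
\begin{equation}\label{Psisum}
  \exp\Bigl(\,\sum_{\ell<r}\Psi_\ell+\OO\bigl(n\Delta^{-(r+1)/2}\bigr)\Bigr).
\end{equation}

The coefficient of $\theta^m$ in $\psi_\lambda$ is $w$ times a polynomial of degree
$m-2$ in~$\lambda$, and the covariances of $Y$ are proportional to $1/w$. So
$w^\ell c_\ell$ is a polynomial in $\lambda$ of degree at most $2\ell$. It is
invariant under $\lambda\mapsto1-\lambda$, as we see by replacing $Y$ by $-Y$.
Hence $\Psi_\ell=\sum_{i=0}^\ell a_{\ell,i}w^{-i}$, where $a_{\ell,i}$ depends only
on~$\Gamma$. Theorem~\ref{terms} gives
$\Psi_\ell=\OO(n\lambda^{(1-\ell)/2}\Delta^{-\ell})$ for all real
$\lambda\in[\Delta^{-2},\frac12]$. Interpolate first at the points $w=j\Delta^{-2}$
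and then at the points $w=1/(4j)$, for $1\le j\le\ell+1$. This gives
\begin{equation}\label{acoef}
  a_{\ell,i}=\OO\bigl(n\Delta^{-\max\{\ell,\,2i+1\}}\bigr).
\end{equation}

For integer $d\ge1$ we have $w\ge1/(2\Delta)$. Hence $\Psi_2=\OO(n\Delta^{-2})$,
and $\Psi_1$ is within $\OO(n\Delta^{-2})$ of its value at $\lambda=\frac12$.
At that point $\psi_{1/2}(\theta)=-\theta^4/192+\cdots$. The identity
$(I+\PP)^{-1}=I-(I+\PP)^{-1}\PP$ and Lemma~\ref{inverse} give
$\operatorname{Var}(Y_j+Y_k)=8/\Delta+\OO(\Delta^{-2})$. Therefore
$c_1=-n/(2\Delta)+\OO(n\Delta^{-2})$ and
$\Psi_1=-n/(4\Delta)+\OO(n\Delta^{-2})$. Corollary~\ref{reghost} follows from
\eqref{Psisum} with $r=3$.

For $\Gamma=K_n$, the diagonal and off-diagonal entries of $wQ^{-1}$ are two
rational functions of~$n$. So each $a_{\ell,i}$ is a rational function of $n$, and
\eqref{acoef} holds without the logarithms. Expanding $a_{\ell,i}$ through the
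term in $n^{1-k}$ leaves a remainder $O(n^{-\max\{k,2i\}})$. Since $1/w=O(n)$, the
product of this with $w^{-i}$ is $O(w^{-\lfloor k/2\rfloor}n^{-k})$. Also
$\det(I+\AA/\Delta)=2(1-1/(n-1))^{n-1}$. Corollary~\ref{regular} follows on taking
$r=2k+2$.
\end{proof}

It is natural to hope that the formula of Theorem~\ref{main}, suitably truncated,
remains asymptotic for all good expanders of large degree. This is false.

\begin{thm}\label{sharp}
Let $n$ be even, let $\Gamma$ be any $3k$-regular graph with $\gamma_0>0$, and let
$r\ge1$ be arbitrary. Let $\rho_1,\rho_2$ be the errors $\rho$ in the formula of
Theorem~\ref{main} for $\lambda_{jk}\equiv\frac13$ and $\lambda_{jk}\equiv\frac23$,
and suppose they are finite. Then $\abs{\rho_1-\rho_2}\ge ne^{-4\pi k}/(10\pi)$.
In particular, they cannot both be bounded if $3k\le\frac15\log n$ and $n\to\infty$.
\end{thm}

\begin{proof}
By complementation, the two cases have the same $\cP$, $Q$ and $c_\ell$. So
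$\rho_1-\rho_2=n(e_r(k)-e_r(2k))$, where
$e_r(k)=s(k)-\sum_{\ell<r}s_\ell k^{-\ell}$. Binet's second formula, integrated by
parts, is
\[
  s(k)=\frac1\pi\int_0^\infty\frac{-\log(1-e^{-2\pi kv})}{1+v^2}\,dv .
\]
Stirling's series arises by expanding $1/(1+v^2)$. Hence, with
$J=\lfloor r/2\rfloor$,
\[
  \abs{e_r(k)-e_r(2k)}=\frac1\pi\int_0^\infty
    \frac{v^{2J}\log(1+e^{-2\pi kv})}{1+v^2}\,dv .
\]
The integrand is at least $e^{-4\pi k}/10$ on $[1,2]$.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{terms}}\label{s:proof}

We work to order $N$, where $N=10(r+1)$ for Theorem~\ref{main} and $N=r+1$ for
Theorem~\ref{terms}. Put $D=6N+1$. For a vector $\alpha$ of non-negative integers
with sum $\abs\alpha$, define
\[
  b_j=\max\Bigl\{1,\frac1{\eta d_j}\Bigr\},\qquad
  b(\alpha)=\prod_{j:\,\alpha_j\ge1}b_j^{\,\alpha_j-1}.
\]
Under the hypotheses of either theorem,
\begin{equation}\label{basic}
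  1/n\le\eps\le\eta\le1,\qquad d_j\le2E\eps,\qquad
  \eps b_j\le1,\qquad\lambda_{jk}b_jb_k\le1 .
\end{equation}
Indeed, $\eps\le\dmin\le1/\eps$, and $d_j=\sum_k\lambda_{kj}\le\eps\sum_kd_k$. The
last two claims follow from $\eps/(\eta d_j)\le\eta$,
$\lambda_{jk}/(\eta d_j)\le\eps/\eta$ and
$\lambda_{jk}/(\eta^2d_jd_k)\le\dmin/d_k$.

Under the hypotheses of Theorem~\ref{main} we also have $\eta\le\eps^{1/2}$.
Moreover, any given quantity of size $L^{O(1)}$ is smaller than any given negative
power of $\eps$, once $c$ is large enough. We use this finitely many times.

\subsection{Interpolating from the pairing model}\label{s:interp}

Let $x_1,\ldots,x_n$ be variables. For $0\le t\le1$ put
\begin{gather*}
  u_j=x_j-1,\qquad y_{jk}=x_jx_k-1,\qquad\bar x=\frac1{2E}\sum_jd_jx_j,\\
  p_{jk}=t\lambda_{jk},\qquad\nu_{jk}=(1-t)\frac{d_jd_k}{2E},\qquad
  W_{jk}=p_{jk}(1-p_{jk})+\nu_{jk},\\
  F_t(x)=e^{(1-t)E(\bar x^2-1)}\prod_{jk\in\Gamma}(1+p_{jk}y_{jk}).
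\end{gather*}
Then $F_t$ is the probability generating function of the degrees of a random
multigraph. It has the edges of $\Gamma$ with probabilities $p_{jk}$, and also
Poisson numbers of edges $jk$ and loops $jj$ with means $\nu_{jk}$ and
$\nu_{jj}/2$. By \eqref{basic},
\begin{equation}\label{spread}
  \sum_k(p_{jk}+\nu_{jk})=d_j,\qquad p_{jk}+\nu_{jk}\le\eps d_j .
\end{equation}
The forms $\frac12\sum_{j,k}W_{jk}(\theta_j\pm\theta_k)^2$ satisfy the bounds
in~\eqref{gap}. This is because $p_{jk}(1-p_{jk})\ge tw_{jk}$, while the weights
$\nu_{jk}$ alone satisfy those bounds with constant $1-t$. Let $Q_t$ be the matrix
of the form with the plus sign.

For integer degrees let $\cP_t=[x^{\dvec}]F_t$. Then $\cP_1=\cP$, and $\cP_t>0$ for
$t<1$. For $0<t<1$ define
\[
  \av f=[x^{\dvec}](fF_t)/\cP_t .
\]
Here $f$ may be a polynomial, or a polynomial divided by one of the factors
$1+p_{jk}y_{jk}$. Since $F_t$ is even and $\sum_jd_j$ is even, $\av f=0$ when $f$
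is an odd function of~$x$.

There is a formal counterpart, which makes sense for real degrees. Write
\[
  \log F_t(e^{\ii\theta})-\ii\sum_jd_j\theta_j
    =-\tfrac12\theta^{\mathsf T}Q_t\theta+V_t(\theta),
\]
so that $V_t$ starts with cubic terms. Let $Y$ be centred Gaussian with covariance
$Q_t^{-1}$. For $f$ a power series in $u$, define formal series in $z$ by
\[
  \av f_z=\frac{\Ex\bigl[f\,e^{V_t(z^{1/2}Y)/z}\bigr]}{\Ex\,e^{V_t(z^{1/2}Y)/z}},
  \qquad
  \sum_{\ell\ge1}c_\ell(t)z^\ell=\log\Ex\,e^{V_t(z^{1/2}Y)/z},
\]
where $f$ is evaluated at $x_j=\exp(\ii z^{1/2}Y_j)$. Only integer powers of $z$
occur, $\av{u^\alpha}_z=O(z^{\abs\alpha/2})$, and $c_\ell(1)=c_\ell$.

Put
\[
  H_k=x_k\partial_k\log F_t-d_k
   =\sum_l\Bigl(\frac{p_{kl}(1-p_{kl})y_{kl}}{1+p_{kl}y_{kl}}+\nu_{kl}y_{kl}\Bigr).
\]
For every polynomial $f$ we have the \emph{loop equations}
\begin{equation}\label{loop}
  \av{x_k\partial_kf+fH_k}=0,\qquad\av{zx_k\partial_kf+fH_k}_z=0 .
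\end{equation}
The first holds because $x_k\partial_k$ multiplies the coefficient of $x^{\dvec}$
by $d_k$. The second is Gaussian integration by parts. Next put
\[
  S=\partial_t\log F_t
   =\sum_{jk\in\Gamma}\frac{\lambda_{jk}y_{jk}}{1+p_{jk}y_{jk}}-E(\bar x^2-1).
\]
Differentiating, term by term in the formal case, gives
\begin{equation}\label{deriv}
  \frac d{dt}\log\cP_t=\av S,\qquad
  \frac d{dt}\Bigl(-\tfrac12\log\det Q_t+\sum_{\ell\ge1}c_\ell(t)z^\ell\Bigr)
    =z^{-1}\av S_z .
\end{equation}

At $t=0$ we have $\det Q_0=2\prod_jd_j$, and the multinomial theorem gives
\begin{equation}\label{Pzero}
\begin{split}
  \cP_0&=\frac{e^{-E}E^E(2E)!}{E!\,(2E)^{2E}}\prod_j\frac{d_j^{\,d_j}}{d_j!}\\
   &=\frac{2}{(2\pi)^{n/2}(\det Q_0)^{1/2}}
     \exp\Bigl(s(2E)-s(E)-\sum_js(d_j)\Bigr).
\end{split}
\end{equation}
Replacing $\dvec$ by $m\dvec$ replaces $F_0$ by $F_0^m$. On the unit torus,
$\abs{F_0}$ is maximal only at $x=\pm(1,\ldots,1)$. So Laplace's method, with $n$
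fixed and $z=1/m\to0$, can be compared with \eqref{Pzero}. It yields
\begin{equation}\label{czero}
  c_\ell(0)=s_\ell\Bigl((2E)^{-\ell}-E^{-\ell}-\sum_jd_j^{-\ell}\Bigr).
\end{equation}
Both sides are rational functions of $\dvec$, so \eqref{czero} holds for all
positive real degrees.

\subsection{Constructing the walk}\label{s:walk}

In Sections~\ref{s:walk}--\ref{s:moments} we assume the hypotheses of
Theorem~\ref{main} and fix $t\in(0,1)$. Define
\[
  M=4D,\qquad T=\lceil1000M\gamma^{-1}\log n\rceil,\qquad\kappa=\eps^{1/10}.
\]
We may assume that $\eps MT^2/\kappa^8$ and $\kappa$ are smaller than any required
absolute constant.

Replace each Poisson variable by $m$ independent parallel edges or loops with the
same total mean. For large $m$, this finite multigraph still satisfies
\eqref{spread}, and it satisfies \eqref{gap} with $\gamma/2$ in place of~$\gamma$.
Our bounds will be uniform in $m$, and we let $m\to\infty$ in
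Section~\ref{s:moments}. An edge $e$ has probability $p_e=1-q_e$ and two
\emph{ends} $h,\bar h$, and we write $p_h=p_e$, $q_h=q_e$. The sum of $p_h$ over the
ends at vertex $j$ is $d_j$. The part of that sum with $\bar h$ at a given vertex is
at most $\eps d_j$.

Give vertex $j$ a set of $d_j$ \emph{slots}. A \emph{configuration} $\omega$
consists of a set of \emph{present} edges, with their ends placed in distinct slots
at the appropriate vertices. Other edges are \emph{absent}, and other slots are
\emph{vacant}. Define
\[
  \wt(\omega)=\prod_{e\text{ absent}}q_e\prod_{e=jk\text{ present}}\frac{p_e}{d_jd_k}.
\]
A \emph{pin} prescribes that a certain edge is absent, or that its ends lie in two
named slots. For a set $\cF$ of pins and a set $B$ of slots, let $Z_\cF(B)$ be the
total weight of the configurations that obey $\cF$ and have vacant set exactly~$B$.
We omit $\cF$ when it is empty.

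Each configuration defines a Markov chain on the $4E$ states $(\sigma,\pm)$, where
$\sigma$ is a slot. From $(\sigma,-)$, with $\sigma$ at vertex $j$, choose an end
$h$ at $j$ with probability $p_h/d_j$.
\begin{enumerate}\itemsep=0pt
\item[1.] If $h$ lies in slot $\sigma'$, go to $(\sigma',-)$.
\item[2.] If $h$ is absent, go to $(\sigma',+)$, with $\sigma'$ uniform among the
 slots at the vertex of~$\bar h$.
\end{enumerate}
From $(\sigma,+)$, proceed as follows.
\begin{enumerate}\itemsep=0pt
\item[3.] If $\sigma$ holds $h$, then with probability $p_h$ go to $(\sigma',+)$,
 with $\sigma'$ uniform among the slots at the vertex of~$\sigma$.
\item[4.] If $\sigma$ holds $h$, then with probability $q_h$ go to $(\sigma',-)$,
 where $\sigma'$ holds $\bar h$.
\item[5.] If $\sigma$ is vacant, go to $(\sigma,-)$.
\end{enumerate}
A step of types 1--4 \emph{uses} the edge of $h$, and we regard $h$ as part of the
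step. Running a step backwards and changing both signs gives a step with the same
probability: types 1 and 3 are exchanged and the others are preserved. We call this
\emph{reversal}. It shows that the chain is doubly stochastic.
The \emph{lazy chain} stays put with probability $\frac12$, and otherwise takes a
step of this chain.

\begin{lemma}\label{mix}
In every configuration, the probability that the lazy chain goes from one given
state to another in $T$ or more steps is $(1+\vartheta)/(4E)$, with
$\abs\vartheta\le\kappa^M/2$.
\end{lemma}

\begin{proof}
Let $f$ be a real function on the states with sum zero. Let $\cE$ be the sum, over
all steps $\xi\to\xi'$ of the original chain, of the probability of the step times
$(f(\xi)-f(\xi'))^2$. Let $f_j^\pm$ be the average of $f(\sigma,\pm)$ over the slots
at~$j$. The law of a step from $(\sigma,-)$ depends only on the vertex
$j(\sigma)$ of~$\sigma$. From this and reversal,
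\begin{equation}\label{within}
  \sum_\sigma\bigl(f(\sigma,\pm)-f^\pm_{j(\sigma)}\bigr)^2\le\cE
  \qquad\text{for each sign.}
\end{equation}
Take an end $h$ at $j$ with $\bar h$ at~$k$. If it is absent, the type~2 steps
through $h$ contribute at least $p_h(f_j^--f_k^+)^2$ to~$\cE$. If $h$ lies in
$\sigma$ and $\bar h$ in $\sigma'$, the type~4 step from $(\sigma',+)$ contributes
$q_h(f(\sigma,-)-f(\sigma',+))^2$. With \eqref{within}, this gives
\[
  \sum_hp_hq_h(f_j^--f_k^+)^2\le9\cE .
\]
Put $\theta=(f^-+f^+)/2$ and $\theta'=(f^--f^+)/2$. The left side equals
\[
  2\sum_{e=jk}p_eq_e\bigl((\theta_j-\theta_k)^2+(\theta'_j+\theta'_k)^2\bigr)
  \ge\frac\gamma2\sum_jd_j\bigl((f_j^-)^2+(f_j^+)^2\bigr),
\]
where we used \eqref{gap} and $\sum_jd_j\theta_j=0$. Therefore
$\norm f_2^2\le20\cE/\gamma$. For a doubly stochastic chain, one lazy step reduces
$\norm f_2^2$ by at least $\cE/4$. Hence
$\abs\vartheta\le4Ee^{-\gamma T/160}\le\kappa^M/2$.
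\end{proof}

From now on a \emph{walk} means $3T$ steps of the lazy chain, with prescribed first
and last states. Give it the measure $\mu_\omega$ equal to $4E$ times its
probability. By Lemma~\ref{mix}, the total measure is within $\kappa^M/2$ of~1.
Divide the walk into three \emph{parts} of $T$ steps. Summing out one part and
using Lemma~\ref{mix}, we obtain three bounds on the marginals of $\mu_\omega$.
\begin{enumerate}\itemsep=0pt
\item[(M1)] The first two parts have at most twice their probability under the
 lazy chain.
\item[(M2)] The same holds for the reversal of the last two parts.
\item[(M3)] The first part and the reversal of the third have at most twice their
 probability under two independent lazy chains.
\end{enumerate}

A \emph{unit} of $\omega$ is an absent edge, a vacant slot, or a present edge
together with its two slots. Steps of types 4 and~5 stay inside a unit. A step of
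types 1--3 is said to \emph{enter} the unit where it ends, and a step of type~2 also
enters the absent edge that it uses. The probability of choosing a given end, or of
arriving at a given slot by a step of type 2 or~3, is at most~$\eps$. So
\begin{equation}\label{enter}
  \text{from any state, a given unit is entered with probability at most }4\eps.
\end{equation}
The steps of types 1--3 cut a walk into \emph{visits}, each confined to one unit.
The \emph{items} of the walk are its visits and its type~2 steps, the unit of the
latter being the absent edge. There are at most $6T+1$ items. The walk \emph{meets}
their units, and it is \emph{proper} if these units are distinct.

\begin{lemma}\label{bad}
Suppose the first and last states lie in different units, and mark at most $10MT$
other units. The walks that are improper or meet a marked unit have measure
$O(\eps MT^2)$.
\end{lemma}

\begin{proof}
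A marked unit that is met is entered in the first two parts or in the reversed
third part. By (M1), (M2) and \eqref{enter}, this has measure $O(\eps MT^2)$.

Now suppose two items have the same unit. If the later one begins in the first two
parts, the chain in (M1) enters a unit that it has already met. If the earlier one
ends in the last two parts, the chain in (M2) does so. Otherwise both chains in (M3)
meet the unit. They start in different units, so at least one of them enters it.
By \eqref{enter}, each of these events has measure $O(\eps T^2)$.
\end{proof}

\subsection{Switching along the walk}\label{s:switch}

Fix pins $\cF$, sets $B$ and $U$ of slots, and distinct slots
$\sigma,\tau\notin B\cup U$ that are not named in~$\cF$. We consider two kinds of
walk, in configurations that obey~$\cF$. A \emph{closing walk} goes from
$(\sigma,-)$ to $(\tau,+)$ when the vacant set is $B\cup\{\sigma,\tau\}$. An
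\emph{opening walk} goes from $(\sigma,+)$ to $(\tau,-)$ when the vacant set is~$B$.
A walk is \emph{good} if it has no step of type~5, the edges used by its steps are
distinct, and none of these edges is pinned or has an end in~$U$. Otherwise it is
\emph{bad}.

\begin{lemma}\label{switch}
The sum of $\wt(\omega)\mu_\omega(\text{\rm good walks})$ over $\omega$ is the same
for closing walks as for opening walks.
\end{lemma}

\begin{proof}
Take a good walk and ignore its idle steps. Each state $(\sigma',-)$ other than the
first state is reached by a step using the edge held by~$\sigma'$. Each state
$(\sigma',+)$ other than the last state is left by such a step. No step accounts in
this way for two states in the same slot. The only states not accounted for are the
two ends of a closing walk, which are in distinct vacant slots. Since the edges
used are distinct, all the states are in distinct slots.

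For each step, from slot $\sigma'$ to slot $\sigma''$, make the following change.
For type~1, move $h$ from $\sigma''$ to $\sigma'$. For type~2, insert the edge with
$h$ in $\sigma'$ and $\bar h$ in $\sigma''$. For type~3, move $h$ from $\sigma'$ to
$\sigma''$. For type~4, delete the edge. Every intermediate slot loses one end and
gains one. A closing walk fills $\sigma$ and $\tau$, and an opening walk vacates
them. The pinned edges and the slots in $B\cup U$ are not affected.

In the new configuration, the same sequence of slots and ends, with all signs
changed and the same idle steps, is a good walk of the other kind. Types 1 and 3
are exchanged, as are types 2 and~4, and repeating the operation undoes it.
Corresponding steps of types 1 and 3 have equal probability and do not change the
weight. A type~2 step has probability $p_e/(d_jd_k)$, the corresponding type~4 step
has probability $q_e$, and inserting $e$ multiplies the weight by
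$p_e/(d_jd_kq_e)$. So the bijection preserves the product of weight and measure.
\end{proof}

Suppose now that $\abs\cF\le8MT$ and $\abs{B\cup U}\le2M$. Mark the pinned edges, the
vacant slots in~$B$, and the units containing a slot of~$U$. A proper walk of either
kind that meets no marked unit is good. Indeed, a visit to a present edge uses that
edge at most once, and the visits to vacant $\sigma$ and $\tau$ contain no step of
type~5.

For closing walks, Lemma~\ref{bad} applies in every configuration. Taking
$U=\emptyset$ in Lemma~\ref{switch}, and ignoring the condition of goodness on the
opening side, we get
\begin{equation}\label{oneside}
  Z_\cF(B\cup\{\sigma,\tau\})\le2Z_\cF(B).
\end{equation}
This is trivially true also if $\cF$ names $\sigma$ or $\tau$.

For opening walks, Lemma~\ref{bad} applies unless an edge joins a slot of
$\{\sigma,\tau\}$ to another slot of $U\cup\{\sigma,\tau\}$. We claim that, if
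$\abs\cF<8MT$, the configurations in which $\sigma$ is joined to a given slot
$\sigma'$ have weight at most $8\eps Z_\cF(B)$. Let $\sigma$ be at $j$ and $\sigma'$
at~$k$, and consider an end $h$ at $j$ with $\bar h$ at~$k$.

If $p_h\le\frac12$, delete the edge, pin it as absent and apply \eqref{oneside}.
This shows that $h$ lies in $\sigma$ and $\bar h$ in $\sigma'$ with weight at most
$4p_hZ_\cF(B)/(d_jd_k)$. These bounds sum to at most $4\eps Z_\cF(B)$.
There are at most $2\eps d_j$ such ends with $p_h>\frac12$, and if there is one then
$d_j\ge1/(2\eps)$. In that case at least half of the slots at $j$ are neither in $B$
nor named in~$\cF$. By symmetry among those slots, $h$ lies in $\sigma$ with weight
at most $2Z_\cF(B)/d_j$. This proves the claim, and the same holds for~$\tau$.

For either kind of walk, let $\mu$ be the measure $\wt(\omega)\mu_\omega$ on pairs
(configuration, walk), divided by the total weight of the configurations concerned.
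We have shown that, when $\abs\cF<8MT$,
\begin{equation}\label{mubad}
  \mu(\text{bad})=O(\eps MT^2),\quad\text{and so}\quad\mu(\text{bad})\le\kappa^8 .
\end{equation}

We now iterate the switching. Let $\cR$ be a set of disjoint pairs of slots, none in
$B$ and none named in~$\cF$. Identifying a set of pairs with its union, define
\[
  Z^\pm_\cF(B,\cR)=\sum_{I\subseteq\cR}(\pm1)^{\abs{\cR\setminus I}}Z_\cF(B\cup I).
\]

\begin{lemma}\label{diff}
If $\abs B+2\abs\cR\le2M$ and $\abs\cF\le1+7T(M-\abs\cR)$, then
\[
  \abs{Z^-_\cF(B,\cR)}\le\kappa^{\abs\cR}Z^+_\cF(B,\cR).
\]
\end{lemma}

\begin{proof}
We use induction on $\abs\cR$, the empty case being trivial. Choose
$\{\sigma,\tau\}\in\cR$. Let $\cR'$ consist of the other pairs, and let $U$ be their
union. Then
\[
  Z^-_\cF(B,\cR)=\sum_{I\subseteq\cR'}(-1)^{\abs{\cR'\setminus I}}
   \bigl(Z_\cF(B\cup I\cup\{\sigma,\tau\})-Z_\cF(B\cup I)\bigr).
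\]
Multiply the weight of each configuration by the total measure of its closing
walks, in the first term, or of its opening walks, in the second. This changes the
sum by at most $\frac12\kappa^MZ^+_\cF(B,\cR)$. For each $I$ the good walks cancel,
by Lemma~\ref{switch}.

Group the bad walks of each kind by their \emph{record}, which lists the steps and
the status of every unit met. A record determines the measure of the walk and the
fact that it is bad. Let $\cJ\subseteq\cR'$ be the set of pairs having a slot in one
of its units. The record says whether those slots are vacant, so it can occur for
only one value of $I\cap\cJ$. For that value, it occurs exactly when at most $6T+1$
further pins are obeyed, and these name no slot of $\cR'\setminus\cJ$. Hence the
signed sum over $I$ of the weight of the configurations containing the record is
$\pm Z^-_{\cF'}(B',\cR'\setminus\cJ)$, for some $\cF'$ and $B'$ to which the
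induction hypothesis applies. The unsigned sum is
$Z^+_{\cF'}(B',\cR'\setminus\cJ)$.

Apply the induction hypothesis and sum over records. We see that the bad walks
contribute at most $\frac12\kappa^{\abs\cR}Z^+_\cF(B,\cR)$, provided that
\begin{equation}\label{holder}
  \int_{\text{bad}}\kappa^{-\abs\cJ}\,d\mu\le\kappa/2
\end{equation}
for each $I$ and each kind of walk. This will finish the proof.

Let $n_1$ be the number of steps in the first two parts that enter a unit containing
a slot of~$U$. Let $n_2$ be the corresponding number for the reversed third part.
The first and last units account for at most one pair each, so
$\abs\cJ\le2+2n_1+2n_2$. By (M1), (M2) and \eqref{enter},
\[
  \int\kappa^{-8n_i}\,d\mu\le2(1+8\eps M\kappa^{-8})^{2T}\le2e\qquad(i=1,2).
\]
By H\"older's inequality and \eqref{mubad}, the left side of \eqref{holder} is at
most $\kappa^{-2}\kappa^4(2e)^{1/2}\le\kappa/2$.
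\end{proof}

\subsection{Bounding the moments}\label{s:moments}

The functional $\av\cdot$ sees the two points $x=\pm(1,\ldots,1)$ equally. To
select one of them we use the polynomial
\[
  \chi(v)=\int_{-1}^v(1-a^2)^D\,da\Big/\int_{-1}^0(1-a^2)^D\,da .
\]
Since $\chi-1$ is odd, $\av{\chi(\bar x)f}=\av f$ for even~$f$. For $i\le D$, the
quotient $\chi(v)/(1+v)^i$ is a polynomial. Cauchy's estimate on $\abs v=2$ shows
that its coefficients have absolute sum at most $C^N$.

\begin{lemma}\label{moments}
Let $\abs\alpha\le D$, and let $\zeta$ be $1$ or $1/(1+p_{jk}y_{jk})$ for some
$jk\in\Gamma$. Then
\[
  \abs{\av{\chi(\bar x)\,\zeta u^\alpha}}\le C^N\kappa^{\abs\alpha}b(\alpha),
  \qquad
  \abs{\av{\chi'(\bar x)\,x_lu^\alpha}}\le C^N\kappa^Db_l\,b(\alpha)
  \quad(1\le l\le n).
\]
\end{lemma}

\begin{proof}
Let $f$ be a product of at most $M$ factors, each of which is $x_j$, $\bar x$,
$x_j\bar x-1$ or $\bar x^2-1$. Call factors of the last two forms \emph{small}.
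Suppose there are $i$ small factors, and that $x_j$ is written explicitly
$\alpha_j$ times. We claim that
\begin{equation}\label{product}
  \abs{\av{\zeta f}}\le C^M\kappa^ib(\alpha).
\end{equation}
It suffices to prove this for the finite multigraph, and then let $m\to\infty$.

If $\zeta=1$, let $\cF=\emptyset$ and $q=1$. Otherwise let $\cF$ pin the edge
$e=jk$ of $\Gamma$ as absent, and let $q=q_e$. Introduce a variable $\hat x_\sigma$
for each slot. Define a linear functional that sends
$\prod_{\sigma\in B}\hat x_\sigma$ to $Z_\cF(B)/(qZ(\emptyset))$, and sends monomials
with a repeated variable to zero. If $B$ has $a_j$ slots at each $j$, counting the
placements of ends in slots gives
\[
  \av{\zeta x^a}=\frac{Z_\cF(B)}{qZ(\emptyset)}
     \prod_j\frac{d_j(d_j-1)\cdots(d_j-a_j+1)}{d_j^{\,a_j}} .
\]
The product is the probability that $a_j$ independent uniform slots at each $j$ are
distinct. So $\av{\zeta f}$ is the expected value of the functional after the
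following substitution. Replace each explicit $x_j$ by the variable of a uniform
slot at $j$, and each $\bar x$ by the variable of a uniform slot, all independently.

We need $Z_\cF(\emptyset)\le4qZ(\emptyset)$. This is clear if $q\ge\frac12$.
Otherwise take $\sigma$ at $j$ and $\tau$ at~$k$. Lemma~\ref{diff} with one pair
gives $Z_\cF(\emptyset)\le2Z_\cF(\{\sigma,\tau\})$. Adding $e$ to the graph shows
that $Z_\cF(\{\sigma,\tau\})\le(q_e/p_e)Z(\emptyset)$, as required. By
\eqref{oneside}, it follows that $Z_\cF(B)\le2^{M+2}qZ(\emptyset)$ for
$\abs B\le2M$. (This weight is zero when $\abs B$ is odd.)

Make the draws for the explicit $x_j$ first, and let $n_0$ be the number of draws
that repeat an earlier one. At most $2n_0$ factors contain a slot that is drawn more
than once. Expand those factors. This leaves at most $2^M$ terms, each either zero
or of the form $\pm Z^-_\cF(B,\cR)/(qZ(\emptyset))$ with $\abs\cR\ge i-2n_0$.
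By Lemma~\ref{diff}, their sum is at most $C^M\kappa^{i-2n_0}$ in absolute value.

The first draw for $x_j$ is never a repeat. Given the past, a later one is a repeat
with probability at most $2M/d_j\le2M\eta b_j$. A draw for $\bar x$ is a repeat with
probability at most $2M/(2E)\le2M\eta$. Since $2M\eta\le\kappa^2$, we get
$\Ex\,\kappa^{-2n_0}\le2^{2M}b(\alpha)$. This proves~\eqref{product}.

For the first assertion, substitute $u_j=x_j(1-\bar x)+(x_j\bar x-1)$ and expand.
In a term containing $(1-\bar x)^i$, write
\[
  \chi(\bar x)(1-\bar x)^i=(1-\bar x^2)^i\,\frac{\chi(\bar x)}{(1+\bar x)^i}.
\]
Every resulting product has $\abs\alpha$ small factors and at most $3D+1$ factors
in all, so \eqref{product} applies. For the second assertion, expand $u^\alpha$ in
powers of $x$, and use $\chi'(\bar x)=O(D)(1-\bar x^2)^D$.
\end{proof}

\subsection{Solving the loop equations}\label{s:loop}

We return to the hypotheses of either theorem, with $0<t<1$. Put
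$K_{jk}=(Q_t^{-1})_{jk}d_k$. By Lemma~\ref{inverse} and \eqref{basic}, there is
$K=L^{O(1)}$, independent of $t$, with $K\ge1$ and
\begin{equation}\label{Kbound}
  \sum_k\abs{K_{jk}}\le K,\qquad\abs{K_{jk}}\le K\eps\quad(k\ne j).
\end{equation}
Let $A=1000KN^2$.

A \emph{term} is an expression $\varphi=z^a\zeta u^\alpha$ with $0\le a\le N$,
$\abs\alpha\le D$, and $\zeta$ as in Lemma~\ref{moments}. Its \emph{grade} is
$\abs\alpha+2a$. We allow $\zeta\ne1$ only when the grade exceeds $2N$. Define
\[
  \norm\varphi=(A^3\eta)^{-a}A^{-\abs\alpha}b(\alpha).
\]
For a linear combination of terms, as written, $\norm\cdot$ is the sum of the norms
of the terms weighted by the absolute values of their coefficients. A term is
\emph{active} if $\alpha\ne0$ and its grade is at most $2N$.

We use the exact expansion
\begin{equation}\label{geom}
  \frac y{1+py}=\sum_{i=0}^{2N-1}(-p)^iy^{i+1}+\frac{p^{2N}y^{2N+1}}{1+py},
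  \qquad y=y_{kl}=u_k+u_l+u_ku_l .
\end{equation}
It gives $H_k=(Q_tu)_k+J_k$. Here $J_k$ is the sum over $l$ of $W_{kl}u_ku_l$ and
of $p_{kl}(1-p_{kl})$ times the part of \eqref{geom} with $1\le i\le2N$, the last
summand being counted as $i=2N$. For an active term $\varphi=z^au^\alpha$, choose
$j$ with $\alpha_j\ge1$, write $u^\alpha=u_jf$, and put
\[
  \cT\varphi=-z^a\sum_k\frac{K_{jk}}{d_k}\bigl(zx_k\partial_kf+fJ_k\bigr).
\]
This is a linear combination of terms. By \eqref{loop},
$\av{\cT\varphi}_z=\av\varphi_z$.

\begin{lemma}\label{contract}
We have $\norm{\cT\varphi}\le\frac12\norm\varphi$ for every active $\varphi$. Also
$\norm S\le E$, when $S$ is expanded by~\eqref{geom}.
\end{lemma}

\begin{proof}
The factor $z^a$ plays no part, so we omit it. Let $f=u^{\alpha'}$. Put $b_k^*=b_k$
if $\alpha'_k\ge1$ and $b_k^*=1$ otherwise. Then $\norm\varphi=\norm fb_j^*/A$, and
fewer than $2N$ indices have $\alpha'_k\ge1$.

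We have $x_k\partial_kf=\alpha'_k(f+f/u_k)$, which has norm at most
$2\alpha'_kA\norm f$. So the $k$th derivative term of $\cT\varphi$ has norm at most
\[
  \frac{2\alpha'_k}{A}\cdot\frac{\abs{K_{jk}}}{\eta d_k\,b_j^*}\,\norm\varphi .
\]
If $\alpha'_k\ge1$, the middle factor is at most $K$. For $k=j$ this holds because
$b_j^*=b_j$, and for $k\ne j$ because $\eps b_k\le1$. The total is at most
$4KN\norm\varphi/A$.

Next let $k\ne l$. Each of the $3^{i+1}$ monomials in $y_{kl}^{i+1}$ has total
degree at least $i+1$, and degree at most $i+1$ in each variable. Since
$p_{kl}b_kb_l\le1$,
\begin{equation}\label{ynorm}
  \norm{f\,p_{kl}^{\,i}\,y_{kl}^{i+1}}\le(3/A)^{i+1}b_k^*b_l^*\norm f .
\end{equation}
Also $\norm{fu_ku_l}=A^{-2}b_k^*b_l^*\norm f$ and
$\norm{fu_k^2}=A^{-2}b_k^*b_k\norm f$. By \eqref{basic} and \eqref{spread},
\[
  \frac{\norm{fJ_k}}{d_k}\le\frac{19b_k^*\norm f}{A^2}
    \Bigl(\eps b_k+\sum_{l\ne k}\frac{W_{kl}}{d_k}b_l^*\Bigr)
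  \le\frac{19(2N+2)b_k^*\norm f}{A^2}.
\]
Similarly \eqref{Kbound} gives $\sum_k\abs{K_{jk}}b_k^*\le K(2N+2)b_j^*$. Altogether
\[
  \norm{\cT\varphi}\le\frac{4KN+19K(2N+2)^2}{A}\,\norm\varphi\le\tfrac12\norm\varphi .
\]

Finally, \eqref{ynorm} with $f=1$ shows that the sum over $\Gamma$ in $S$ has norm
at most $4E/A$. Since $d_jb_j/(2E)\le1$, we have
$\norm{\bar x^2-1}\le2/A+2/A^2$. So $\norm S\le E$.
\end{proof}

\begin{lemma}\label{compare}
Under the hypotheses of either theorem,
\begin{equation}\label{formal}
  \bigl|[z^\ell]\av S_z\bigr|\le E(A^3\eta)^\ell\qquad(0\le\ell\le N).
\end{equation}
Under the hypotheses of Theorem~\ref{main},
\begin{equation}\label{true}
  \Bigl|\av S-\sum_{\ell=0}^N[z^\ell]\av S_z\Bigr|\le E\,\eps^{N/10}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\ell\le N$, and let $m_1$ be the maximum of
$\abs{[z^\ell]\av\varphi_z}/\norm\varphi$ over the finite set of terms. The ratio is
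zero for terms of grade above $2N$. It is at most $(A^3\eta)^\ell$ for powers of~$z$.
For active terms it is at most $m_1/2$, by Lemma~\ref{contract}. Hence
$m_1\le(A^3\eta)^\ell$, which gives~\eqref{formal}.

For \eqref{true} we may assume $A\kappa\le1$, $A\eta\le\kappa^2$ and $A^3\eta\le1$.
Let $\av\varphi_+$ be $\av{\chi(\bar x)\varphi}$ evaluated at $z=1$, and put
\[
  \operatorname{err}(\varphi)=\av\varphi_+-\sum_{\ell=0}^N[z^\ell]\av\varphi_z,
  \qquad\delta=C^N(A\kappa)^{2N+1},
\]
with $C$ as in Lemma~\ref{moments}. Powers of $z$ have error zero. If
$\varphi=z^a\zeta u^\alpha$ has grade above $2N$, then Lemma~\ref{moments} gives
\[
  \abs{\operatorname{err}(\varphi)}=\abs{\av\varphi_+}
   \le C^N(A\kappa)^{\abs\alpha}(A^3\eta)^a\norm\varphi
   \le C^N(A\kappa)^{\abs\alpha+2a}\norm\varphi\le\delta\norm\varphi .
\]
If $\varphi=z^au_jf$ is active, apply the first equation of \eqref{loop} to
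$\chi(\bar x)f$. This gives
\[
  \av\varphi_+-\av{\cT\varphi}_+
    =-\frac1{2E}\sum_kK_{jk}\av{\chi'(\bar x)x_kf}.
\]
Since $b_k/(2E)\le\eps b_k\le1$, Lemma~\ref{moments} bounds the right side by
\[
  KC^N\kappa^Db(\alpha)\le C^NA^{2N+1}\kappa^D\norm\varphi\le\delta\norm\varphi .
\]
So the maximum $m_2$ of $\abs{\operatorname{err}(\varphi)}/\norm\varphi$ satisfies
$m_2\le m_2/2+\delta$. Thus $m_2\le2\delta$, and $2\delta\le\eps^{N/10}$ if $c$ is
large enough. Finally, $S$ is even, so $\av S=\av S_+$, and $\norm S\le E$.
\end{proof}

\subsection{Completing the proof}\label{s:finish}

By \eqref{czero} and the definition of $\Phi_\ell$,
\begin{equation}\label{Phi}
  \Phi_\ell=c_\ell(1)-c_\ell(0)+s_\ell\bigl((2E)^{-\ell}-E^{-\ell}\bigr).
\end{equation}
We have $\abs{s_\ell}\le(\ell-1)!$. Also $1/E\le2\eps/\dmin=2\eta^2$ by
\eqref{basic}, so $E^{-r}\le E(2\eta)^{r+1}$. By \eqref{deriv} and \eqref{formal},
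$\abs{c_r(1)-c_r(0)}\le E(A^3\eta)^{r+1}$. Since $A=L^{O(1)}$, this proves
Theorem~\ref{terms}.

For Theorem~\ref{main}, recall that $N=10(r+1)$ and $\eps\le\eta$. We may assume
$A^3\eta\le\frac12$. The series $\av S_z$ has no constant term, so
Lemma~\ref{compare} gives
\[
  \frac d{dt}\log\cP_t=\sum_{\ell=1}^r[z^\ell]\av S_z+O\bigl(E(A^3\eta)^{r+1}\bigr)
\]
uniformly for $0<t<1$. The right side is bounded and $\cP_t$ is continuous on
$[0,1]$, so $\cP_1>0$. Integrating by means of \eqref{deriv},
\[
  \log\frac{\cP}{\cP_0}=-\frac12\log\frac{\det Q}{\det Q_0}
   +\sum_{\ell=1}^{r-1}\bigl(c_\ell(1)-c_\ell(0)\bigr)
   +O\bigl(E(A^3\eta)^{r+1}\bigr).
\]
Now substitute \eqref{Pzero} and \eqref{Phi}, and note that
$\widehat\cP=2(2\pi)^{-n/2}(\det Q)^{-1/2}e^{-\sum_js(d_j)}$. What remains is the
error in truncating Stirling's series for $s(2E)-s(E)$ before order~$r$. This is at
most $2\,r!\,E^{-r}\le2\,r!\,E(2\eta)^{r+1}$. Hence $\abs\rho\le E(L^c\eta)^{r+1}$
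for a large enough absolute constant~$c$. The second bound on $\rho$ follows from
$\eta\le\eps^{1/2}$ and $L^c\le\eps^{-1/4}$. \qed

\section*{Appendix: The inverse of a matrix}

The following elementary estimate was used in Sections~\ref{s:cases}
and~\ref{s:loop}.

\begin{lemma}\label{inverse}
Let $n\ge3$ and $0<\gamma\le1$. Let $W$ be a symmetric non-negative $n\times n$
matrix with row sums $v_j\le d_j$ and entries $W_{jk}\le\eps d_j$, where all
$d_j>0$. Put $V=\operatorname{diag}(v_j)$, and suppose that
$\theta^{\mathsf T}(V+W)\theta\ge\gamma\sum_jd_j\theta_j^2$ for all~$\theta$. Then
$v_j\ge\gamma d_j/2$, and $P=V^{-1}W$ satisfies
\[
  K_0:=\norm{(I+P)^{-1}}_\infty
   =O\Bigl(\gamma^{-1}\log\frac{\sum_jv_j}{\min_jv_j}\Bigr).
\]
The numbers $K_{jk}=((V+W)^{-1})_{jk}d_k$ satisfy \eqref{Kbound} with
$K=4K_0/\gamma^2$.
\end{lemma}

\begin{proof}
Taking $\theta$ to be a coordinate vector gives
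$2v_j\ge v_j+W_{jj}\ge\gamma d_j$. The matrix $P$ is stochastic and self-adjoint for
the inner product with weights $v_j$. Its spectrum lies in $[\gamma-1,1]$. So
$R=(I-P)/2$ has $\norm R_\infty\le1$ and spectrum in $[0,1-\gamma/2]$, whence
\[
  \norm{R^a}_\infty\le\min\Bigl\{1,\,
    \Bigl(\frac{\sum_jv_j}{\min_jv_j}\Bigr)^{1/2}(1-\gamma/2)^a\Bigr\}.
\]
Summing $(I+P)^{-1}=\frac12\sum_{a\ge0}R^a$ gives the bound on~$K_0$. The entries of
$P$ are at most $2\eps/\gamma$, and $(I+P)^{-1}=I-(I+P)^{-1}P$. So the off-diagonal
entries of $(I+P)^{-1}$ are at most $2K_0\eps/\gamma$ in absolute value. Finally,
$K_{jk}=((I+P)^{-1})_{jk}\,d_k/v_k$ and $d_k/v_k\le2/\gamma$.
\end{proof}

\end{document}
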